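\documentclass[DIV=12]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,booktabs,tikz-cd,hyperref}

\numberwithin{equation}{section}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{remarkIntro}{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\SC}{\mathcal{SC}}
\newcommand{\SCu}{\mathcal{SC}^{+}}
\newcommand{\SCv}{\mathcal{SC}^{\mathrm{vor}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\LM}{\mathcal{LM}}
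\newcommand{\Pois}{\mathcal{P}\mathrm{ois}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Spc}{\mathsf{Spc}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator*{\colim}{colim}

\title{The homotopy type of the Swiss-Cheese operads}
\author{Claude}
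\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the obstruction to formality found by Livernet characterizes the Swiss-Cheese operad.
Over any field, the cochains of this operad are determined by their cohomology, their purely open part, and the non-vanishing of that obstruction.
For operads in spaces, the last condition is automatic in positive characteristic.
In dimension $2$, the result needs no hypothesis on the open part and also holds for plain dg operads.
In dimensions $\geq 3$, we deduce an explicit rational model, of dimension $(r+2s)!/(s+1)!$ in arity $(r,s)$.
We also classify all operads whose components split like those of the Swiss-Cheese operad, and we show that Voronov's variant and the full operad have the same maps to any reduced operad.
\end{abstract}

\tableofcontents

\addsec{Introduction}

The Swiss-Cheese operad of Voronov~\cite{Vor99} describes an algebra over the little $(n+1)$-cubes operad $\C_{n+1}$ acting on an algebra over $\C_n$.
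It is the geometry behind Kontsevich's formality theorem and behind higher Hochschild complexes~\cite{Kon99,Tho16}.
It has a closed and an open color, and three versions are in use:
\[
  \SCv_{n+1} \subset \SC_{n+1} \subset \SCu_{n+1}.
\]
The largest has operations of arity zero and the middle one does not.
In Voronov's version, an operation with open output must moreover have an open input.

Two theorems describe the rational homotopy type of $\C_n$.
It has a small model, namely its own cohomology.
It is also the only rational homotopy type with that cohomology, at least for $n \geq 3$ not divisible by $4$~\cite{FW20}.
For the Swiss-Cheese operad, the cohomology is not a model.
This was shown by Livernet~\cite{Liv15} for $\SC_{n+1}$ (see also Willwacher~\cite{Wil17}) and by Idrissi--Vieira~\cite{IV24} for $\SCv_{n+1}$.
The latter authors stress the need for small models.
Willwacher~\cite{Wil15} gave a real model, built from graph complexes and configuration space integrals, and Idrissi~\cite{Idr17} gave a rational model for $n=1$, built from a Drinfeld associator.
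We prove Swiss-Cheese analogues of both theorems about $\C_n$.

Write $\cO(r,s)$ for the operations of a two-colored operad $\cO$ with $r$ open inputs, $s$ closed inputs and open output.
Call $\partial\cO = \cO(-,0)$ its \emph{boundary}.
Composing with an operation $\iota \in \cO(0,1)$ turns an open input into a closed one, and gives a commutative square
\begin{equation}\tag{$*$}\label{square}
  \begin{tikzcd}
    \cO(2,0) \ar[r] \ar[d] & \cO(1,1) \ar[d] \\
    \cO(1,1) \ar[r] & \cO(0,2).
  \end{tikzcd}
\end{equation}
For the Swiss-Cheese operad, this square glues $S^n$ out of two hemispheres.
We call $\cO$ \emph{nondegenerate} if~\eqref{square} is a homotopy pushout on chains, or dually a homotopy pullback on cochains.
When $\cO$ has the homology of $\SCu_{n+1}$, this says that one scalar is nonzero, namely the Massey product of~\cite{Liv15}.

In the next statement, a Hopf cooperad is a cooperad in $E_\infty$-algebras up to homotopy (Section~\ref{sec chains}).
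An operad is reduced if its spaces of operations of arity $0$ and $1$ are contractible.

\begin{theoremIntro}\label{thmA}
  Let $\K$ be any field and let $n \geq 1$.
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item Let $\cA$ be a Hopf cooperad over $\K$ with the cohomology of $\SCu_{n+1}$, such that $\partial\cA \simeq C^*(\C_n;\K)$.
          Then $\cA \simeq C^*(\SCu_{n+1};\K)$ if and only if $\cA$ is nondegenerate.
    \item If $\K$ has positive characteristic and $\cA$, as in \textup{(i)}, is given by the cochains of a reduced operad in spaces, then $\cA$ is always nondegenerate.
    \item A dg operad over $\K$ with the homology of $\SCu_2$ is quasi-isomorphic to $C_*(\SCu_2;\K)$ if and only if it is nondegenerate.
  \end{enumerate}
\end{theoremIntro}

\begin{remarkIntro}
  The hypothesis on $\partial\cA$ is automatic for $n = 1$, since the cohomology of $\C_1$ lies in degree $0$.
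  In particular, the mod $p$ cochains of $\SCu_2$ are determined, among those of reduced operads in spaces, by their cohomology alone.
  For strict Hopf cooperads over $\Q$ with $\Q$ in arities $0$ and $1$, the hypothesis is also automatic when $n \geq 3$ and $4 \nmid n$, by~\cite[Theorem~A$'$]{FW20}.
  An integral version is given in Corollary~\ref{cor integral}.
\end{remarkIntro}

Theorem~\ref{thmA} lets one certify a model by computing its cohomology and a single square, with no integrals.
We apply it to the operad $\cM_{n+1} = \mathbb{P}_{[n+1,n]}$ that governs shifted coisotropic structures~\cite{MS18}, recalled in Definition~\ref{def M}.

\begin{theoremIntro}\label{thmB}
  For $n \geq 2$, the dual of the dg Hopf operad $\cM_{n+1}$ is a rational model of $\SCu_{n+1}$, that is, $\cM_{n+1}^\vee \simeq C^*(\SCu_{n+1};\Q)$.
  Its components have total dimension
  \[
    \dim \cM_{n+1}(r,s) = \frac{(r+2s)!}{(s+1)!}.
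  \]
  Discarding components gives models of $\SC_{n+1}$ and $\SCv_{n+1}$.
\end{theoremIntro}

\begin{remarkIntro}
  If one forgets the Hopf structure, this equivalence can also be assembled from Safronov's description of $\mathbb{P}_{[n+1,n]}$-algebras~\cite{Saf18}, the additivity theorem of Carmona--\v{S}vraka~\cite{CS25} and the formality of $\C_n$.
  Our claim concerns the rational homotopy type, and its proof does not use Poisson additivity.
\end{remarkIntro}

The closest earlier work is due to Turchin~\cite{Tur24}.
He considers ``appropriate'' operads, whose components split as products like those of $\SCu_{n+1}$.
He proves that a map from $\SCu_{n+1}$ to such an operad is freely determined by its restriction to the boundary.
He also notes that he knows no appropriate operads other than the Swiss-Cheese operads and their localizations~\cite[Remark~1.4]{Tur24}.
We classify them all.
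We use a homotopy invariant form of his definition, and call these operads \emph{collared} (Definition~\ref{def collared}).

\begin{theoremIntro}\label{thmC}
  The $\infty$-category of collared operads is equivalent to the $\infty$-category of triples $(\cP,\cQ,\kappa)$, where $\cP$ and $\cQ$ are reduced one-colored operads and $\kappa : \cP \otimes \C_1 \to \cQ$ is a map from the derived Boardman--Vogt tensor product.
  Here $\cP$ is the boundary and $\cQ$ is the closed part.
  The operad $\SCu_{n+1}$ corresponds to Dunn's equivalence $\C_n \otimes \C_1 \simeq \C_{n+1}$.
\end{theoremIntro}

Finally, Voronov's version carries as much information as the full operad.

\begin{theoremIntro}\label{thmD}
  For $n \geq 1$ and any reduced relative operad $\cO$, the restriction maps
  \[
    \Map(\SCu_{n+1},\cO) \to \Map(\SC_{n+1},\cO) \to \Map(\SCv_{n+1},\cO)
  \]
  are weak equivalences.
  Consequently, $\Map(\SCv_{m+1},\SCv_{n+1}) \simeq \Map(\C_m,\C_n)$ for all $m,n \geq 1$.
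\end{theoremIntro}

The one-colored analogue is due to Horel--Krannich--Kupers~\cite{HKK22}.
Theorem~\ref{thmD} gives a short proof of the main theorem of~\cite{IV24} (Remark~\ref{rmk IV}).

We leave two cases open.
We prove no analogue of Theorem~\ref{thmA}(iii) for $n \geq 2$.
We also cannot remove the hypothesis on the boundary for $n = 2$ over $\Q$, where it involves the intrinsic formality of $\C_2$ (see the introduction of~\cite{FW20}).

\paragraph{Proof strategy}

We regard the two colors of an operad as the two objects of its universal algebra, and we show that the closed color is the \emph{center} of the open one, in the sense of Lurie~\cite{HA}.
In a collared operad this holds for formal reasons.
This yields Theorem~\ref{thmC} and extends Turchin's theorem from $\C_n$ to arbitrary boundaries; his case would suffice for Theorem~\ref{thmA}(i)--(ii).
A dg operad has no diagonal, so we compute the center directly as a Hochschild complex.
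In both settings we obtain a comparison map with the Swiss-Cheese operad, and the square~\eqref{square} decides whether it is an equivalence.
In characteristic $p$, the identity $P^0 = \mathrm{id}$ in the Steenrod algebra forces the $\Z/p$-Tate cohomology in arity $p$ to vanish, and this rules out degeneracy.
Theorem~\ref{thmD} comes from the contractibility of a Ran space.

\section{Background, conventions, and notation}

We use the language of $\infty$-categories, and all limits and colimits are homotopical.
The $\infty$-category of spaces is $\Spc$.

\subsection{Relative operads}

A \emph{relative operad} $\cO$ has two colors $\cc$ and $\oo$, and its operations with closed output have only closed inputs.
These operations form an operad $\cO^\cc$, the \emph{interior} of $\cO$.
We write $\Map$ for the derived space of color-preserving maps.
A relative operad is \emph{reduced} if $\cO^\cc(0)$, $\cO^\cc(1)$, $\cO(0,0)$, $\cO(1,0)$ and $\cO(0,1)$ are contractible.
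We then choose $\iota \in \cO(0,1)$, and we can forget inputs by composing with operations of arity zero.

\begin{definition}\label{def collared}
  A reduced relative operad $\cO$ is \emph{collared} if the following maps are weak equivalences for all $r,s \geq 0$:
  \begin{enumerate}[label=(C\arabic*),nosep]
    \item the map $\iota \circ - : \cO^\cc(s) \to \cO(0,s)$;
    \item the map $\cO(r,s) \to \cO(r,0) \times \cO(0,s)$ that forgets inputs.
  \end{enumerate}
\end{definition}

A map of collared operads is thus an equivalence as soon as it is one on boundaries and on interiors.

\subsection{The little cubes and Swiss-Cheese operads}\label{sec cubes}

Let $I_\cc = (0,1)^{n+1}$ and $I_\oo = [0,1) \times (0,1)^n$.
The \emph{bottom} of $I_\oo$ is $\{0\} \times (0,1)^n$.
For a finite colored set $X$, let $I_X$ be the corresponding disjoint union of cubes.
Let $\Emb(X,Y)$ be the space of embeddings $I_X \to I_Y$ that send bottoms to bottoms and that are products of increasing affine maps on each cube.
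The spaces $\Emb(X,\cc)$ and $\Emb(X,\oo)$ form the operad $\SCu_{n+1}$.
Its boundary is equivalent to $\C_n$ and its interior is $\C_{n+1}$.
We remove all operations of arity zero to get $\SC_{n+1}$.
We further remove the components of arity $(0,s)$ to get $\SCv_{n+1}$.

The \emph{center} of a cube of color $\oo$ means the center of its bottom.
A point of $I_Y$ has color $\oo$ if it lies on a bottom, and color $\cc$ otherwise.
Taking centers is a homotopy equivalence from $\Emb(X,Y)$ to the space of color-preserving injections $X \to I_Y$.
Hence $\SCu_{n+1}(r,s) \simeq \Conf_r(\R^n) \times \Conf_s(\R^{n+1})$, and $\SCu_{n+1}$ is collared.

\begin{lemma}\label{lem hemispheres}
  For $\SCu_{n+1}$, the square~\eqref{square} is a homotopy pushout of spaces.
\end{lemma}
\begin{proof}
  Take for $\iota$ the inclusion $I_\cc \subset I_\oo$.
  To two cubes, assign the direction from the midpoint of the lower face of the first to that of the second.
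  This maps the square, by equivalences, to the square formed by $S^{n-1}$, the two closed hemispheres and $S^n$.
\end{proof}

We use the following facts from~\cite{Coh76}, for $n \geq 1$.
The homology of $\C_{n+1}$ is the operad $\Pois_{n+1}$ of unital Poisson algebras with a bracket of degree $n$; it is free of rank $s!$ in arity $s$.
The algebra $H^*(\C_{n+1}(s))$ is generated by classes $\omega_{ij}$ of degree $n$, pulled back from arity $2$.
Its part of degree $nj$ is a direct sum indexed by the partitions of $\{1,\dots,s\}$ into $s-j$ blocks, compatibly with permutations.
Finally, $H^*(\C_{n+1}(s+1))$ is free over $H^*(\C_{n+1}(s))$ on $1, \omega_{1,s+1}, \dots, \omega_{s,s+1}$.

\subsection{Algebras and centers}\label{sec centers}

We identify operads in spaces with Lurie's $\infty$-operads~\cite{CHH18}.
The envelope $\Env(\cO)$~\cite[\S2.2.4]{HA} is the symmetric monoidal $\infty$-category of finite colored sets, with
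\[
  \Map(X,Y) = \coprod_{\varphi : X \to Y} \prod_{y \in Y} \cO(\varphi^{-1}(y); y).
\]
An $\cO$-algebra in $\sD$ is a symmetric monoidal functor $\Env(\cO) \to \sD$.
If $\cO$ is reduced, then $\Map(\cO',\cO)$ is the union of those components of the space of $\cO'$-algebras in $\Env(\cO)$ that send $\cc$ to $\cc$ and $\oo$ to $\oo$.

Let $\LM$ be the relative operad whose algebras are pairs of an associative algebra (color $\cc$) and a left module (color $\oo$).
An algebra over $\cP \otimes \LM$ in $\sD$ is such a pair in $\Alg_\cP(\sD)$.
Dunn's theorem~\cite[5.1.2.2]{HA} says that taking products of cubes gives an equivalence $\C_n \otimes \C_1 \simeq \C_{n+1}$.

Let $B$ be an object of an $\infty$-category that is left tensored over a monoidal $\infty$-category $\mathsf{A}$.
A \emph{center} of $B$ is a final object among algebras in $\mathsf{A}$ acting on $B$.
A \emph{centralizer} of $\mathrm{id}_B$ is a final object among objects $A \in \mathsf{A}$ equipped with maps $1 \to A$ and $A \otimes B \to B$ and with a homotopy from the composite $B \to B$ to the identity.
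By~\cite[5.3.1.8]{HA}, if a centralizer exists, then a center exists and has the same underlying object.

\subsection{Chains and cochains}\label{sec chains}

We view dg operads as operads enriched in the derived $\infty$-category of $\K$.
Operads with fixed colors are algebras over a $\Sigma$-free colored operad, so two dg operads are equivalent in this sense exactly when they are quasi-isomorphic~\cite{WY24}.
The functor $C_*$ on operads has a right adjoint $\Omega^\infty$, computed in each arity.

Let $\mathbb{T}$ be the multi-sorted algebraic theory of relative operads.
Relative operads in spaces are equivalent to product-preserving functors $\mathbb{T} \to \Spc$~\cite{Ber06}.
A \emph{Hopf cooperad} over $\K$ is a product-preserving functor from $\mathbb{T}$ to the opposite of the $\infty$-category of $E_\infty$-algebras over $\K$.
We write morphisms in the direction of algebras.
Over $\Q$, the $E_\infty$-algebras may be replaced by commutative dg algebras, and strict Hopf cooperads give examples.
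The phrase ``$\cA$ has the cohomology of $\cO$'' means that $H^*(\cA) \cong H^*(\cO;\K)$ as Hopf cooperads.

If $\cO$ has homology of finite type, then $C^*(\cO;\K)$ is a Hopf cooperad by the K\"unneth theorem.
The functor $|A| = \Map(A,\K)$ takes tensor products of algebras to products and is adjoint to cochains.
So $|\cA|$ is a relative operad in spaces, and
\begin{equation}\label{eq adjunction}
  \Map(\cA, C^*(\cO;\K)) \simeq \Map(\cO,|\cA|).
\end{equation}
The maps of Definition~\ref{def collared} come from morphisms of $\mathbb{T}$.
Being collared therefore makes sense for $\cA$, depends only on $H^*(\cA)$, and implies that $|\cA|$ is collared.

\section{Classification of collared operads}

\subsection{Definition of the basic collared operads}

\begin{definition}
  Given reduced operads $\cP$, $\cQ$ and a map $\kappa : \cP \otimes \C_1 \to \cQ$, let $\Sw(\kappa)$ be the pushout
  \[
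    \Sw(\kappa) = (\cP \otimes \LM) \sqcup_{\cP \otimes \C_1} \cQ.
  \]
\end{definition}

An algebra over $\Sw(\kappa)$ is a $\cQ$-algebra $A$ together with a left module over $\kappa^*A$ in $\cP$-algebras.

\begin{proposition}\label{prop Sw}
  The operad $\Sw(\kappa)$ is collared, with boundary $\cP$ and interior $\cQ$.
\end{proposition}
\begin{proof}
  Let $\sD$ be the $\infty$-category of presheaves on the groupoid of finite colored sets, with Day convolution.
  Let $X$ and $Y$ be the presheaves represented by $\cc$ and $\oo$.
  By the formula for free algebras~\cite[\S3.1.3]{HA}, the values of the free $\Sw(\kappa)$-algebra on $(X,Y)$ are the spaces of operations of $\Sw(\kappa)$.

  On the other hand, free modules are tensor products~\cite[\S4.2.4]{HA}.
  So this free algebra is the pair $(F_\cQ X,\ \kappa^*F_\cQ X \otimes F_\cP Y)$, where $F$ denotes free algebras.
  It follows that $\Sw(\kappa)$ is a relative operad with interior $\cQ$, and that the action $\alpha \in \Sw(\kappa)(1,1)$ induces equivalences
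  \[
    \cP(r) \times \cQ(s) \to \Sw(\kappa)(r,s), \qquad (p,q) \mapsto \alpha(q,p).
  \]
  In particular $\Sw(\kappa)$ is reduced.
  Write $1$ for the operations of arity zero.
  Since $\alpha(1,p) \simeq p$, the boundary is $\cP$.
  Since $\alpha(q,1) \simeq \iota \circ q$, condition (C1) holds.
  The map (C2) sends $\alpha(q,p)$ to $(\alpha(1,p), \alpha(q,1))$, so it is an equivalence too.
\end{proof}

\subsection{Proof of the classification}

\begin{proposition}\label{prop center}
  Let $\cP$ be a reduced operad and let $\cO$ be collared.
  Then the restriction map $\Map(\cP \otimes \LM, \cO) \to \Map(\cP, \partial\cO)$ is a weak equivalence.
\end{proposition}
\begin{proof}
  Let $\sE = \Env(\cO)$, and let $\sE_\cc = \Env(\cO^\cc)$ be its full subcategory of sets with only closed elements.
  The two conditions of Definition~\ref{def collared} translate as follows.
  \begin{enumerate}[label=(\alph*)]
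    \item The inclusion $\sE_\cc \subset \sE$ has a right adjoint $R$, which recolors all elements as closed.
          Its counit is a tensor product of copies of $\iota$ and of identities.
    \item If $X$ has only closed elements and $Y$ only open ones, then $X \to X \otimes Y \leftarrow Y$ is a coproduct in $\sE$.
  \end{enumerate}
  Indeed, the formula for mapping spaces in $\sE$ reduces (a) to (C1) and (b) to (C2).

  Put $\mathsf{A} = \Alg_\cP(\sE_\cc)$ and $\mathsf{B} = \Alg_\cP(\sE)$, and fix $B \in \mathsf{B}$ with underlying object $\oo$.
  As $\cP(0)$ is contractible, the unit is initial in $\mathsf{A}$ and in $\mathsf{B}$~\cite[3.2.1.8]{HA}.
  The functor $R$ is lax symmetric monoidal, so it induces a right adjoint to $\mathsf{A} \subset \mathsf{B}$~\cite[7.3.2.13]{HA}.
  The underlying object of $RB$ is $\cc$.

  For $A \in \mathsf{A}$, we claim that $A \to A \otimes B \leftarrow B$ is a coproduct in $\mathsf{B}$.
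  By (b), it is a pointwise coproduct of functors $\Env(\cP) \to \sE$.
  Now $\mathsf{B}$ is the limit of the $\infty$-categories $\Fun(\Env(\cP)^k, \sE^l)$ over the twisted arrow category of finite pointed sets~\cite{GHN17}.
  Our diagram is a pointwise coproduct in each of them, hence a coproduct in the limit.

  It follows that, naturally in $A$,
  \[
    \Map_{B/}(A \otimes B, B) \simeq \Map_{\mathsf{B}}(A,B) \simeq \Map_{\mathsf{A}}(A,RB).
  \]
  Since the unit of $\mathsf{A}$ is initial, this says that $RB$ is a centralizer of $\mathrm{id}_B$.
  So $B$ has a center $Z$ in $\mathsf{A}$, with underlying object $\cc$.

  The fiber of the restriction map over $B$ is the space of algebras in $\mathsf{A}$ that act on $B$ and have underlying object $\cc$.
  The canonical map from such an algebra to $Z$ is an equivalence, because $\cO^\cc(1)$ is contractible.
  The fiber is therefore the space of final objects of an $\infty$-category that has one, and it is contractible.
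\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
  Let $\cO$ be collared.
  By Proposition~\ref{prop center}, the identity of $\partial\cO$ has an essentially unique extension $\varepsilon : \partial\cO \otimes \LM \to \cO$.
  Let $\kappa_\cO : \partial\cO \otimes \C_1 \to \cO^\cc$ be its closed part.
  The map $\varphi \mapsto \varepsilon \circ (\varphi \otimes \LM)$ is a section of the equivalence of Proposition~\ref{prop center}, hence its inverse.
  Therefore
  \[
    \Map(\Sw(\kappa),\cO) \simeq \Map(\cP,\partial\cO) \times_{\Map(\cP \otimes \C_1,\cO^\cc)} \Map(\cQ,\cO^\cc).
  \]
  The right-hand side is the space of maps of triples from $(\cP,\cQ,\kappa)$ to $(\partial\cO,\cO^\cc,\kappa_\cO)$.

  If $\cO = \Sw(\kappa')$, then $\varepsilon$ is the canonical map by uniqueness, so $\kappa_\cO = \kappa'$.
  Thus $\Sw$ is fully faithful.
  For any $\cO$, the map $\Sw(\kappa_\cO) \to \cO$ is an equivalence on boundaries and interiors, so it is an equivalence.
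  Thus $\Sw$ is essentially surjective.

  Finally, model $\LM$ by the suboperad of $\SCu_1$ in which operations with open output have exactly one open input.
  Taking products of cubes gives a map $\C_n \otimes \LM \to \SCu_{n+1}$.
  It is the standard equivalence on the boundary and Dunn's map on the closed part.
\end{proof}

We recover two known results.
The first is a case of the additivity theorem of~\cite{CS25}, and the second is Turchin's theorem~\cite[Theorem~A]{Tur24}.

\begin{corollary}\label{cor turchin}
  We have $\SCu_{n+1} \simeq \C_n \otimes \LM$.
  For any collared $\cO$, restriction gives an equivalence $\Map(\SCu_{n+1},\cO) \simeq \Map(\C_n,\partial\cO)$.
\end{corollary}

\begin{remark}
  By Theorem~\ref{thmC}, the space of collared operads with prescribed boundary $\C_m$ and interior $\C_k$ is $\Map(\C_{m+1},\C_k)$.
  Every endomorphism of $\C_{n+1}$ is invertible~\cite[Theorem~B]{HKK22}.
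  So $\SCu_{n+1}$ is, up to equivalence, the only collared operad with boundary $\C_n$ and interior $\C_{n+1}$.
\end{remark}

\section{Uniqueness in dimension 2}

We first prove Theorem~\ref{thmA}(iii).
The vector spaces $\K[\Sigma_k]$, which form the associative operad, carry the Hochschild cosimplicial structure.
The following computation is well known.

\begin{lemma}\label{lem acyclic}
  The cohomology of $\K[\Sigma_\bullet]$ is $\K$, concentrated in degree $0$.
\end{lemma}
\begin{proof}
  Write a permutation as a word $x_0\, w(x_1,\dots,x_k)\, x_{k+1}$.
  For $0 \leq i \leq k+1$, the $i$th coface replaces $x_i$ by $x_i x_{i+1}$ and renumbers the letters of higher index.
  Cut the word into maximal runs $x_i x_{i+1} \cdots x_j$.
  The cofaces only change the lengths of the runs, so the complex splits according to the pattern of runs.

  Let $N$ be the complex with one generator for each length $\ell \geq 1$, whose differential is an isomorphism for $\ell$ odd and zero for $\ell$ even.
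  It is acyclic.
  A pattern with $m \geq 2$ runs contributes a shift of $N^{\otimes m}$.
  The pattern with one run contributes the part $\ell \geq 2$ of $N$, whose cohomology is $\K$ in length $2$, that is, for $k = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(iii)]
  Necessity follows from Lemma~\ref{lem hemispheres}.
  Let $\cO$ be a relative dg operad with $H_*(\cO) \cong H_*(\SCu_2)$.
  We construct a map $\Phi : C_*(\SCu_2) \to \cO$.

  Let $\sD$ be the derived $\infty$-category of dg presheaves on the envelope of $\cO$, with Day convolution.
  The representable presheaves $h_\cc$ and $h_\oo$ span the operad $\Omega^\infty\cO$ inside $\sD$.
  So it suffices to make $(h_\cc,h_\oo)$ into an $\SCu_2$-algebra.
  Define $\sD_\cc$ in the same way from $\cO^\cc$.
  The symmetric monoidal functor $i_! : \sD_\cc \to \sD$ preserves representables, and its right adjoint $i^*$ is restriction.

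  The homology of $\partial\cO$ lies in degree $0$, so $\partial\cO$ is equivalent to the associative operad.
  This makes $B = h_\oo$ an associative algebra in $\sD$.
  By~\cite[5.3.1.15 and 5.3.1.30]{HA}, $B$ has a center $Z$ in $\Alg_{\C_1}(\sD)$, whose underlying object is the totalization of the Hochschild cosimplicial object $\hom(B^{\otimes\bullet},B)$.
  The counit $i_!i^*Z \to Z$ is a map of $\C_2$-algebras.
  Hence $(i_!i^*Z, B)$ is an algebra over $\C_1 \otimes \LM \simeq \SCu_2$.

  The value of $i^*Z$ on $s$ closed inputs is the totalization of $\cO(\bullet,s)$.
  By (C2) for $\SCu_2$, there is an isomorphism of cosimplicial graded vector spaces
  \[
    H_*(\cO(\bullet,s)) \cong \K[\Sigma_\bullet] \otimes H_*(\cO(0,s)),
  \]
  in which the second factor is constant.
  By Lemma~\ref{lem acyclic}, the spectral sequence of the totalization is concentrated in cosimplicial degree $0$ from its second page on, so it converges strongly.
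  The projection $i^*Z \to i^*B$ is therefore an equivalence.
  A cycle representing $\iota$ gives an equivalence $h_\cc \to i^*B$, by (C1) in homology.
  Thus $i_!i^*Z \simeq h_\cc$, and we obtain $\Phi$.

  By construction, $\Phi$ is a quasi-isomorphism on boundaries.
  Composing $\iota$ with the closed unit gives the open unit, so $\Phi_*$ is nonzero on both $\iota$ and the closed unit.
  It is then bijective in arity $(1,1)$, where homology is spanned by the product $b \cdot \iota(a)$.

  Now suppose that $\cO$ is nondegenerate.
  Comparing the two squares~\eqref{square}, we see that $\Phi_*$ is bijective in arity $(0,2)$, hence on the interior in arity $2$.
  The operad $H_*(\SCu_2)$ is generated by its boundary, by $\iota$, and by its closed operations of arities $0$ and $2$.
  So $\Phi_*$ is surjective, and it is bijective because the dimensions agree.
\end{proof}

\section{Uniqueness in all dimensions}

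\subsection{Proof of the criterion over any field}

A Hopf cooperad with the cohomology of $\SCu_{n+1}$ is collared.
Theorem~\ref{thmA}(i) therefore follows from Lemma~\ref{lem hemispheres} and the next result.

\begin{proposition}\label{prop criterion}
  Let $\cA$ be a collared Hopf cooperad with $\dim H^*(\cA^\cc(s)) \leq s!$ for all $s$.
  Any equivalence $\partial\cA \to C^*(\C_n;\K)$ has an essentially unique extension $\Phi : \cA \to C^*(\SCu_{n+1};\K)$.
  The following are equivalent:
  \begin{enumerate}[label=\textup{(\alph*)},nosep]
    \item $\Phi$ is an equivalence;
    \item $\cA$ is nondegenerate;
    \item $\Phi$ is nonzero on $H^n(\cA^\cc(2))$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  For the extension, combine~\eqref{eq adjunction} with Corollary~\ref{cor turchin} for $\cO = |\cA|$.
  Lemma~\ref{lem hemispheres} shows that (a) implies (b).

  The map $\Phi$ is an equivalence in arity $(2,0)$ by assumption, and in arity $(1,1)$ because both algebras are equivalent to $\K$.
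  If (b) holds, it is therefore an equivalence in arity $(0,2)$, and (C1) gives (c).

  If (c) holds, the image of $H^*(\cA^\cc(s))$ contains all the classes $\omega_{ij}$, so it is all of $H^*(\C_{n+1}(s))$.
  By the bound on dimensions, $\Phi$ is an equivalence on interiors.
  Both sides are collared, so (a) holds.
\end{proof}

\subsection{Proof of the nondegeneracy in positive characteristic}

Let $\K$ have characteristic $p$, and let $G \subset \Sigma_p$ be generated by a $p$-cycle.
For a $G$-space $X$ with bounded cohomology, let $\hat H^*_G(X)$ be the Tate cohomology of $G$ with coefficients in $C^*(X;\K)$.
It receives a map from the Borel cohomology $H^*_G(X)$.
It is computed by a spectral sequence starting from $\hat H^*(G;H^*(X))$, to which free $\K[G]$-modules contribute nothing.

The next lemma says that the action of $G$ looks free, even though we assume nothing about it beyond cohomology.

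\begin{lemma}\label{lem tate}
  Let $\cQ$ be a reduced operad in spaces with the $\K$-cohomology of $\C_{n+1}$.
  Then $\hat H^*_G(\cQ(p)) = 0$.
\end{lemma}
\begin{proof}
  Let $G$ permute the first $p$ inputs of $\cQ(p+1)$.
  Consider the equivariant maps
  \[
    \cQ(2) \times \cQ(p) \xrightarrow{\ \sigma\ } \cQ(p+1), \qquad
    \cQ(p+1) \xrightarrow{\ \rho\ } \cQ(p), \qquad
    \cQ(p+1) \xrightarrow{\ \pi\ } \cQ(2)^p.
  \]
  Here $\sigma$ is composition in the first input, $\rho$ forgets the last input, and the $i$th component of $\pi$ keeps the inputs $i$ and $p+1$.
  Since $\cQ(1)$ is contractible, $\rho\sigma$ is equivariantly homotopic to the second projection.
  For the same reason, $\pi\sigma$ is equivariantly homotopic to the first projection followed by the diagonal.

  By Section~\ref{sec cubes}, $\rho^*$ is injective on cohomology, and its cokernel is a free $\K[G]$-module.
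  So $\rho^*$ is bijective on Tate cohomology.
  Hence the image of
  \[
    \sigma^* : \hat H^*_G(\cQ(p+1)) \to H^*(\cQ(2)) \otimes \hat H^*_G(\cQ(p))
  \]
  lies in $1 \otimes \hat H^*_G(\cQ(p))$.

  Let $x$ generate $H^n(\cQ(2))$, and let $Px \in H^{np}_G(\cQ(2)^p)$ be its external $p$th power.
  The restriction of $Px$ to the diagonal lies in $H^*(\cQ(2)) \otimes H^*(G)$, and its coefficients are the Steenrod operations on $x$~\cite[Chapter~VII]{SE62}.
  As $x$ has top degree, only the zeroth operation survives, and it is the identity.
  So this restriction is $x \otimes e$ with $0 \neq e \in H^{n(p-1)}(G)$.

  Applying the previous paragraph to $\pi^*Px$, we find that $e$ maps to zero in the ring $\hat H^*_G(\cQ(p))$.
  But $e$ is invertible in $\hat H^*(G)$, as its degree is even when $p$ is odd.
  So the ring is zero.
\end{proof}

The last step adapts the proof of~\cite[Theorem~B]{HKK22}, where the freeness of the action is known in advance.

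\begin{proof}[Proof of Theorem~\ref{thmA}(ii)]
  Let $\cA = C^*(\cO;\K)$ and $\cQ = \cO^\cc$, and let $\Phi$ be as in Proposition~\ref{prop criterion}.
  The group $G$ acts freely on the partitions of $\{1,\dots,p\}$ other than the two trivial ones.
  So the cohomology groups of $\cQ(p)$ and of $\C_{n+1}(p)$ are free $\K[G]$-modules in all degrees other than $0$ and $n(p-1)$.
  Each Tate spectral sequence thus has two rows.

  Both converge to zero by Lemma~\ref{lem tate}, so in each of them the differential between the two rows is bijective.
  The map $\Phi$ is bijective on the bottom row, which is nonzero, hence also on the top row.
  In particular, $\Phi$ is nonzero on $H^{n(p-1)}(\cQ(p))$.
  This group is spanned by products of classes pulled back from $H^n(\cQ(2))$.
  So condition (c) of Proposition~\ref{prop criterion} holds.
\end{proof}

\begin{corollary}\label{cor integral}
  Let $n \geq 3$, and let $\cO$ be a reduced relative operad with simply connected components and $\partial\cO \simeq \C_n$.
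  If $H_*(\cO;\Z) \cong H_*(\SCu_{n+1};\Z)$ as Hopf operads, then $\cO \simeq \SCu_{n+1}$.
\end{corollary}
\begin{proof}
  By Whitehead's theorem, $\cO$ is collared.
  Corollary~\ref{cor turchin} gives a map $\SCu_{n+1} \to \cO$ that is an equivalence on boundaries.
  By the proof above, it is bijective on mod $p$ cohomology for every $p$.
  All homology groups are finitely generated, so it is an integral homology equivalence, hence an equivalence.
\end{proof}

\section{A finite rational model}

In this section $\K = \Q$ and $n \geq 2$.
We use homological degrees, and $[n]$ raises degrees by $n$.

\subsection{Definition of the model}

Let $\g$ be a dg Lie algebra with a bracket of degree $n-1$.
Its Chevalley--Eilenberg complex $\CE(\g)$ is the coalgebra $\Sym(\g[n])$ with its usual differential.
The coderivations of $\CE(\g)$ form an ordinary dg Lie algebra, which we identify with $\Hom(\CE(\g),\g)[n]$.

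For a $\Pois_n$-algebra $B$, let $Z(B) \subset \Hom(\CE(B),B)$ consist of the maps that are derivations in each variable.
With the convolution product and the bracket of coderivations, $Z(B)$ is a dg $\Pois_{n+1}$-algebra~\cite{MS18}.
It is the algebra of shifted polyvector fields, with the Schouten bracket and the Poisson differential.

\begin{definition}[\cite{MS18}]\label{def M}
  An algebra over $\cM = \cM_{n+1}$ consists of a $\Pois_{n+1}$-algebra $A$, a $\Pois_n$-algebra $B$ and a morphism of dg $\Pois_{n+1}$-algebras $f : A \to Z(B)$.
\end{definition}

Thus $\cM$ is generated by two Poisson structures and by the components $f_k(a;b_1,\dots,b_k)$ of $f$, for $k \geq 0$.
The operation $f_k$ has degree $nk$.
Up to sign, its differential is the Schouten bracket of $f_{k-1}$ with the Poisson bracket of $B$.

A polyvector field on $B$ extends uniquely to a $B'$-multilinear one on $B \otimes B'$, and similarly with the two factors exchanged.
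Multiplying these extensions gives a morphism of dg $\Pois_{n+1}$-algebras $Z(B) \otimes Z(B') \to Z(B \otimes B')$, as one checks on arguments in $B$ or $B'$.
So $\cM$-algebras can be tensored.
This makes $\cM$ a cocommutative Hopf operad, with the usual coproducts on the Poisson operads and, with Koszul signs,
\[
  \Delta f_k(a;b_1,\dots,b_k) = \sum_{I \sqcup J = \{1,\dots,k\}} \pm \Bigl( f_{|I|}(a;b_I) \prod_{j \in J} b_j \Bigr) \otimes \Bigl( f_{|J|}(a;b_J) \prod_{i \in I} b_i \Bigr).
\]

\subsection{Proof that it is a model}

\begin{proposition}\label{prop homology M}
  We have $\cM^\cc = \Pois_{n+1}$, $\partial\cM = \Pois_n$ and $\dim \cM(r,s) = (r+2s)!/(s+1)!$.
  Moreover, the map
  \[
    \Pois_n(r) \otimes \Pois_{n+1}(s) \to \cM(r,s), \qquad x \otimes y \mapsto x \cdot f_0(y),
  \]
  is a quasi-isomorphism.
\end{proposition}
\begin{proof}
  We describe the free algebra $(A,B)$ on finite-dimensional graded vector spaces $V$ (closed) and $W$ (open), both placed in weight $1$.
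  The statements then follow by taking multilinear parts.

  \emph{Step 1: the free algebra.}
  We have $A = \Sym(L)$, where $L[n]$ is the ordinary free Lie algebra on $V[n]$.
  A morphism $A \to Z(B)$ is the same as a chain map $V \to Z(B)$.
  Let $\g$ be the free algebra on $W$ for the following structure: a dg Lie bracket of degree $n-1$, and a chain map from $V[n]$ to the coderivations of $\CE(\g)$.
  Forgetting differentials, the second datum is an arbitrary linear map $V \otimes \CE(\g) \to \g$.
  By induction on the weight, $\g$ is therefore free as a graded Lie algebra on
  \begin{equation}\label{eq generators}
    W \oplus \bigl( V \otimes \CE(\g) \bigr).
  \end{equation}

  Extend the bracket and the operations $f_k(v;-)$ to $\Sym(\g)$ by the Leibniz rule.
  The Jacobi identity and the formula for the differential of $f_k$ still hold, since they are identities between multiderivations that hold on $\g$.
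  The resulting $\cM$-algebra has the required universal property, so $B = \Sym(\g)$.

  Let $F(w,v) = \sum \dim \cM(r,s)\, w^r v^s / r!\,s!$.
  By~\eqref{eq generators} and the Poincar\'e--Birkhoff--Witt theorem, $F = 1/(1-w-vF)$.
  Hence
  \[
    F = \sum_{s \geq 0} \frac{1}{s+1}\binom{2s}{s} \frac{v^s}{(1-w)^{2s+1}},
  \]
  which gives the stated dimensions.

  \emph{Step 2: a comparison of coalgebras.}
  Let $\h \subset \g$ be the free Lie algebra on $W$.
  The Lie algebra $L[n]$ acts on $\CE(\g)$ by coderivations.
  Its enveloping algebra is the tensor algebra $U = T(V[n])$, and the action gives a map of dg coalgebras
  \[
    \Theta : U \otimes \CE(\h) \to \CE(\g).
  \]
  As $\g$ is free as a graded Lie algebra and has positive weights, the projection
  \[
    q : \CE(\g) \to \Q \oplus (\g/[\g,\g])[n] = \Q \oplus W[n] \oplus \bigl( V[n] \otimes \CE(\g) \bigr)
  \]
  is a quasi-isomorphism.
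  So is the projection $q_\h : \CE(\h) \to \Q \oplus W[n]$.

  For $v \in V[n]$ and $x \in \CE(\g)$, we have $q(v \cdot x) = v \otimes x$.
  In particular, the differential of the last summand above is that of the tensor product.
  Under the splitting $U \otimes \CE(\h) = \CE(\h) \oplus (V[n] \otimes U \otimes \CE(\h))$, we thus have
  \[
    q \Theta = q_\h \oplus (\mathrm{id}_{V[n]} \otimes \Theta).
  \]
  Since $V$ has weight $1$, induction on the weight shows that $\Theta$ is a quasi-isomorphism.

  \emph{Step 3: conclusion.}
  By the Poincar\'e--Birkhoff--Witt theorem, the source of $\Theta$ is the coalgebra $\Sym((L \oplus \h)[n])$.
  On primitive elements, $\Theta$ is the map $\theta : L \oplus \h \to \g$ given by $f_0$ and the inclusion.
  Filter both coalgebras by symmetric degree, so that $\Theta$ induces $\Sym^k(\theta[n])$ on the graded pieces.
  In a given weight, the pieces with $k \geq 2$ involve only lower weights.
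  By induction on the weight again, $\theta$ is a quasi-isomorphism.
  So is $\Sym(\theta) : \Sym(L) \otimes \Sym(\h) \to B$, and this is the map of the statement because $f_0$ is multiplicative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
  The components of $\cM$ are finite-dimensional, so $\cM^\vee$ is a Hopf cooperad.
  We check the hypotheses of Proposition~\ref{prop criterion}.

  The components of arity at most $1$ are $\Q$, and (C1) is the case $r = 0$ of Proposition~\ref{prop homology M}.
  The map (C2) is the coproduct followed by the insertion of units.
  It sends $x \cdot f_0(y)$ to $x \otimes f_0(y)$, so it is a quasi-isomorphism.
  Thus $\cM^\vee$ is collared.
  Its interior has dimension $s!$ in arity $s$.
  Its boundary $\Pois_n^\vee$ is equivalent to $C^*(\C_n;\Q)$ by the formality of $\C_n$ as a Hopf operad with units~\cite[Theorem~B]{FW20}.

  It remains to examine the square.
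  The description of the free algebra gives the following bases:
  \begin{align*}
    \cM(2,0) &: \quad b b', \quad \{b,b'\}; \\
    \cM(1,1) &: \quad f_0(a)\, b, \quad \{f_0(a),b\}, \quad f_1(a;b); \\
    \cM(0,2) &: \quad f_0(a) f_0(a'), \quad \{f_0(a),f_0(a')\}, \quad f_1(a;f_0(a')), \quad f_1(a';f_0(a)).
  \end{align*}
  So~\eqref{square} is a pushout of chain complexes along injections, and $\cM$ is nondegenerate.
\end{proof}

\section{Voronov's operad}

We prove Theorem~\ref{thmD}.
Let $\sS = \Env(\SCu_{n+1})$, whose mapping spaces are the spaces $\Emb(X,Y)$.
Let $\sV = \Env(\SCv_{n+1})$.
Its morphisms are the embeddings for which each cube of $Y$ contains a cube of $X$ of its own color.
We will obtain $\sS$ from $\sV$ by making the unit initial and then inverting two unary operations.

\subsection{Making the unit initial}

\begin{lemma}\label{lem initial}
  There is an essentially surjective symmetric monoidal functor $\sV \to \sW$ with the following properties.
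  \begin{enumerate}[label=\textup{(\alph*)}]
    \item If the unit of a small symmetric monoidal $\infty$-category $\sD$ is initial, restriction is an equivalence between the spaces of symmetric monoidal functors $\sW \to \sD$ and $\sV \to \sD$.
    \item We have $\Map_\sW(X,Y) \simeq \colim_{Z \in \sV^{\mathrm{op}}} \Map_\sV(X \sqcup Z, Y)$.
          Composition takes the disjoint union of the auxiliary objects $Z$.
          The functor $j : \sW \to \sS$ given by \textup{(a)} forgets the cubes of $Z$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Give $\hat\sV = \Fun(\sV,\Spc)$ the Day convolution, and put $h^X = \Map(X,-)$.
  The terminal object $T = \colim_Z h^Z$ is a commutative algebra.
  Let $\sW^{\mathrm{op}} \subset \Mod_T(\hat\sV)$ be the full subcategory of the modules $T \otimes h^X$.
  Then $\Map_\sW(X,Y) = (T \otimes h^X)(Y)$, which gives the formula in (b) and the description of composition.

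  The objects $T \otimes h^X$ corepresent jointly conservative functors that preserve colimits.
  So $\Mod_T(\hat\sV) \simeq \hat\sW$ as symmetric monoidal $\infty$-categories.
  By~\cite[\S4.8.5]{HA}, extensions to $\Mod_T(\hat\sV)$ of a symmetric monoidal left adjoint $F : \hat\sV \to \hat\sD$ correspond to algebra maps $F(T) \to 1$.
  The unit $1 = h^1$ of $\hat\sD$ is terminal, so these maps form a contractible space.
  Restricting to corepresentables gives (a).
  The extension is $1 \otimes_{F(T)} F(-)$, which gives the description of $j$.
\end{proof}

\subsection{Definition of the saturated configurations}

\begin{definition}
  An embedding in $\Emb(X \sqcup Z, Y)$ is \emph{saturated} if:
  \begin{itemize}[nosep]
    \item each cube of $Y$ of color $\cc$ contains a cube of $Z$;
    \item each component of the bottom of $I_Y$, with the centers of $X$ removed, contains a center of $Z$.
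  \end{itemize}
\end{definition}

Saturated embeddings form a union of components of $\Map_\sV(X \sqcup Z,Y)$.
Precomposing with a morphism $Z' \to Z$ of $\sV$ preserves both saturation and its failure.
So they define a union of components $\Map^{\mathrm{sat}}_\sW(X,Y) \subset \Map_\sW(X,Y)$.

The next proof adapts the argument for the contractibility of the Ran space~\cite[3.4.1]{BD04}.
It uses twice the following theorem~\cite[A.3.1]{HA}.
Suppose a poset indexes open subsets of a space in an order-preserving way, and that for each point the indices of the subsets containing it form a weakly contractible poset.
Then the space is the homotopy colimit of these subsets.

\begin{lemma}\label{lem ran}
  The functor $j$ induces an equivalence $\Map^{\mathrm{sat}}_\sW(X,Y) \to \Emb(X,Y)$.
\end{lemma}
\begin{proof}
  Fix $x \in \Emb(X,Y)$.
  We may assume that its cubes are small, with disjoint compact closures in $I_Y$.
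  Let $M$ be the complement of these closures.
  Since $n+1 \geq 2$, it meets each cube of $Y$ in a connected set.
  Let $E(Z)$ be the space of embeddings of $Z$ into $M$ whose union with $x$ is saturated.
  By the Fadell--Neuwirth fibration, the homotopy fiber over $x$ is $\colim_Z E(Z)$.

  Let $\mathcal{U}$ be the set of finite families $U$ of disjoint colored cubes in $M$ whose union with $x$ is saturated.
  Order it by $U' \leq U$ if $U'$ is contained in $U$ and the inclusion is a morphism of $\sV$.
  Let $R_U$ be the set of finite subsets of $\bigcup U$ that meet each cube of $U$ in a point of that cube's color.
  Let $R$ be the union of the sets $R_U$.
  For $F \in R$, the poset $\{U \mid F \in R_U\}$ is cofiltered, as one sees by taking small cubes around the points of $F$.

  The configurations of $Z$ whose image lies in $R_U$ form an open set, and taking centers shows that it is equivalent to $\Map_\sV(Z,U)$.
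  The theorem quoted above therefore gives $E(Z) \simeq \colim_U \Map_\sV(Z,U)$, naturally in $Z$.
  A representable presheaf has contractible colimit, so $\colim_Z E(Z)$ is the classifying space $|\mathcal{U}|$.

  Give $R$ the topology with basis the sets $R_U$.
  Taking small cubes shows that the union $R \times R \to R$ is continuous, and it preserves each $R_U$.
  The space $R$ is path connected.
  Indeed, given $F,F' \in R$, we can slide each point of $F'$ to a point of $F$.
  A point of the bottom moves within its component of the bottom of $M$, which meets $F$ by saturation.
  Any other point moves through the interior until the last moment.
  This joins $F \cup F'$ to $F$, and symmetrically to $F'$.
  Sliding inside the cubes of $U$ shows that $R_U$ is path connected too.

  A path connected space with an associative, commutative and idempotent product is weakly contractible.
  Indeed, on each homotopy group the product has the form $(a,b) \mapsto \phi(a)\phi(b)$, with $\phi \circ \phi = \phi$ and $\phi(a)^2 = a$.
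  Then $\phi(a) = \phi(\phi(a))^2 = \phi(a)^2$, so $\phi(a)$ and $a$ are trivial.
  Thus $R$ and all the $R_U$ are weakly contractible.
  Applying the quoted theorem again, $|\mathcal{U}| \simeq R \simeq *$.
\end{proof}

\subsection{Proof of the comparison}

\begin{proof}[Proof of Theorem~\ref{thmD}]
  Choose saturated elements $e_\cc \in \Map_\sW(\cc,\cc)$ and $e_\oo \in \Map_\sW(\oo,\oo)$.
  For a colored set $X$, let $e_X$ be their tensor product over $X$.
  Let $\Sigma$ be the class of tensor products of copies of $e_\cc$, $e_\oo$ and identities.
  The functor $j$ inverts $\Sigma$.

  For any $g \in \Map_\sW(X,Y)$, the composite $g e_X$ is saturated.
  To see this, consider a cube $y$ of $Y$.
  If it contains no cube of $X$ of its own color, then it contains an auxiliary one, by the definition of $\sV$, and this is enough.
  Otherwise $e_X$ supplies the auxiliary cubes.
  When $n = 1$ and $y$ has color $\oo$, we use here that $e_\oo$ puts one on each side of every open input.

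  Precomposition with $e_X$ therefore lands in the saturated part.
  On that part it is an equivalence, by Lemma~\ref{lem ran}.
  Hence
  \[
    \colim \Bigl( \Map_\sW(X,-) \xrightarrow{e_X^*} \Map_\sW(X,-) \xrightarrow{e_X^*} \cdots \Bigr) \simeq \Map_\sS(X,j(-)).
  \]
  The right-hand side inverts $\Sigma$, and the map to it from $\Map_\sW(X,-)$ is a $\Sigma$-local equivalence.
  So it is the functor corepresented by $X$ on $\sW[\Sigma^{-1}]$.
  This proves that $\sW[\Sigma^{-1}] \simeq \sS$.
  By~\cite[4.1.7.4]{HA}, symmetric monoidal functors out of $\sS$ are those out of $\sW$ that invert $\Sigma$.

  Now let $\cO$ be reduced.
  The unit of $\Env(\cO)$ is initial.
  Any symmetric monoidal functor $\sW \to \Env(\cO)$ that preserves the two colors inverts $\Sigma$, since $\cO^\cc(1)$ and $\cO(1,0)$ are contractible.
  With Lemma~\ref{lem initial}(a), this gives $\Map(\SCu_{n+1},\cO) \simeq \Map(\SCv_{n+1},\cO)$.

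  The same proof works for $\SC_{n+1}$.
  One drops the requirement on colors in the definitions of $\sV$ and $R_U$, and calls an embedding saturated when each cube of $Y$ contains a cube of $Z$.
  In the sliding argument, points may then leave the bottom.

  For the last assertion, note that a map $\SCv_{m+1} \to \SCu_{n+1}$ automatically lands in $\SCv_{n+1}$, and apply Corollary~\ref{cor turchin}.
\end{proof}

\begin{remark}\label{rmk IV}
  Let $H = H_*(\SCu_{n+1};\K)$, and suppose that $C_*(\SCv_{n+1};\K)$ is formal.
  We get a map $\SCv_{n+1} \to \Omega^\infty H$ that induces the identity on homology.
  It lands in the components of augmentation $1$, which form a reduced operad.
  By Theorem~\ref{thmD} it extends to a map $C_*(\SCu_{n+1}) \to H$.
  This map is a quasi-isomorphism in arities $(2,0)$ and $(1,1)$, and in arity $(0,2)$ by (C1).
  So $H$ is nondegenerate.
  This is false: all differentials of $H$ vanish, and the part of degree $n$ of $H(0,2)$ splits off the square~\eqref{square}.
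  We recover the theorem of Idrissi--Vieira~\cite{IV24}.
\end{remark}

\addsec{Table of notation}

\begin{center}
  \begin{tabular}{lll}
    \toprule
    Notation & Meaning & Defined in \\
    \midrule
    $\cO(r,s)$ & operations with $r$ open and $s$ closed inputs & Introduction \\
    $\partial\cO$, $\cO^\cc$ & boundary and interior & Introduction, \S1.1 \\
    $\SCu$, $\SC$, $\SCv$ & the three Swiss-Cheese operads & \S\ref{sec cubes} \\
    $\LM$ & operad for an algebra and a left module & \S\ref{sec centers} \\
    $|\cA|$ & realization of a Hopf cooperad & \S\ref{sec chains} \\
    $\Sw(\kappa)$ & collared operad classified by $\kappa$ & \S2.1 \\
    $\cM_{n+1}$ & the finite rational model & Definition~\ref{def M} \\
    $\sV$, $\sW$, $\sS$ & envelopes and the intermediate category & \S6 \\
    \bottomrule
  \end{tabular}
\end{center}

\begin{thebibliography}{HKK22}
\bibitem[BD04]{BD04} A. Beilinson, V. Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.
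\bibitem[Ber06]{Ber06} J. Bergner, Rigidification of algebras over multi-sorted theories, \emph{Algebr. Geom. Topol.} 6 (2006).
\bibitem[CHH18]{CHH18} H. Chu, R. Haugseng, G. Heuts, Two models for the homotopy theory of $\infty$-operads, \emph{J. Topol.} 11 (2018).
\bibitem[Coh76]{Coh76} F. Cohen, The homology of $\C_{n+1}$-spaces, $n \geq 0$, in \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, 1976.
\bibitem[C\v{S}25]{CS25} V. Carmona, A. \v{S}vraka, Additivity of constructible factorization algebras over manifolds with corners, arXiv:2510.26504.
\bibitem[FW20]{FW20} B. Fresse, T. Willwacher, The intrinsic formality of $E_n$-operads, \emph{J. Eur. Math. Soc.} 22 (2020); arXiv:1503.08699.
\bibitem[GHN17]{GHN17} D. Gepner, R. Haugseng, T. Nikolaus, Lax colimits and free fibrations in $\infty$-categories, \emph{Doc. Math.} 22 (2017).
\bibitem[HA]{HA} J. Lurie, \emph{Higher Algebra}, 2017.
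\bibitem[HKK22]{HKK22} G. Horel, M. Krannich, A. Kupers, Two remarks on spaces of maps between operads of little cubes, arXiv:2211.00908.
\bibitem[Idr17]{Idr17} N. Idrissi, Swiss-Cheese operad and Drinfeld center, \emph{Israel J. Math.} 221 (2017).
\bibitem[IV24]{IV24} N. Idrissi, R. V. Vieira, Non-formality of Voronov's Swiss-Cheese operads, \emph{Q. J. Math.} 75 (2024).
\bibitem[Kon99]{Kon99} M. Kontsevich, Operads and motives in deformation quantization, \emph{Lett. Math. Phys.} 48 (1999).
\bibitem[Liv15]{Liv15} M. Livernet, Non-formality of the Swiss-cheese operad, \emph{J. Topol.} 8 (2015).
\bibitem[MS18]{MS18} V. Melani, P. Safronov, Derived coisotropic structures I: affine case, \emph{Selecta Math.} 24 (2018).
\bibitem[Saf18]{Saf18} P. Safronov, Braces and Poisson additivity, \emph{Compos. Math.} 154 (2018).
\bibitem[SE62]{SE62} N. Steenrod, D. Epstein, \emph{Cohomology operations}, Annals of Math. Studies 50, 1962.
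\bibitem[Tho16]{Tho16} J. Thomas, Kontsevich's Swiss cheese conjecture, \emph{Geom. Topol.} 20 (2016).
\bibitem[Tur24]{Tur24} V. Turchin, Mapping spaces of Swiss cheese operads, arXiv:2410.02190.
\bibitem[Vor99]{Vor99} A. Voronov, The Swiss-cheese operad, \emph{Contemp. Math.} 239 (1999).
\bibitem[Wil15]{Wil15} T. Willwacher, Models for the $n$-Swiss Cheese operads, arXiv:1506.07021.
\bibitem[Wil17]{Wil17} T. Willwacher, (Non-)formality of the extended Swiss Cheese operads, arXiv:1706.02945.
\bibitem[WY24]{WY24} D. White, D. Yau, Smith ideals of operadic algebras in monoidal model categories, \emph{Algebr. Geom. Topol.} 24 (2024).
\end{thebibliography}

\end{document}
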